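\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sym}{{\rm sym}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Extremals for an anisotropic Sobolev inequality]
{Uniqueness of extremals for an anisotropic fractional Sobolev inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the critical Sobolev inequality associated with the operator $L=(-\Delta_x)^s-\partial_{yy}$ in $\R^n\times\R$.
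Its extremals are not radial, and no formula for them is known.

For all $n\ge1$ and all $s\in(0,1)$, we prove that the extremal is unique up to the symmetries of the inequality, and that it is nondegenerate.
This yields a stability estimate of Bianchi--Egnell type.
We also obtain uniqueness and nondegeneracy of ground states of $Lu+u=u^p$ for every subcritical $p>1$.

The proofs rest on a new property of positive solutions: their averages over balls in the $x$ variable are totally positive of order two.
\end{abstract}

\maketitle

\section{Introduction and results}

The subject of this paper is the sharp Sobolev inequality for the operator
\[L=(-\Delta_x)^s-\partial_{yy},\qquad z=(x,y)\in\R^n\times\R,\quad n\ge1,\quad s\in(0,1).\]
This operator is homogeneous of degree two under the dilations $\delta_\lambda(x,y)=(\lambda^{1/s}x,\lambda y)$.
The corresponding dimension and critical exponents are
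\[Q=1+\frac ns>2,\qquad 2^*=\frac{2Q}{Q-2},\qquad p_*=2^*-1=\frac{n+3s}{n-s}.\]
Let $E(v)=\int vLv$, and let $\cD$ be the completion of $C^\infty_c(\R^{n+1})$ in the norm $E^{1/2}$. All functions are real valued.
The inequality reads
\begin{equation}\label{sob}
S\,\|v\|_{2^*}^2\le E(v)\qquad\text{for all }v\in\cD,
\end{equation}
where $S=S(n,s)>0$ is the best constant.

For the Laplacian, the extremals of the Sobolev inequality were found by Aubin \cite{Au} and Talenti \cite{Ta}, and for the fractional Laplacian by Lieb \cite{Li}; see also \cite{CLO}.
Their nondegeneracy leads to the stability estimates of \cite{BE,CFW}.
For the subcritical equation $(-\Delta)^su+u=u^p$, uniqueness is due to Kwong \cite{Kw} when $s=1$.
When $s<1$, uniqueness and nondegeneracy of ground states were proved by Frank and Lenzmann \cite{FL} and by Frank, Lenzmann and Silvestre \cite{FLS}.
All these results use radial symmetry or conformal invariance.

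Neither is available for $L$, and much less is known.
When $n=1$, the equation $Lu+u=u^p$ describes solitary waves of Benjamin--Ono--Zakharov--Kuznetsov equations \cite{EPB} and standing waves of the half-wave Schr\"odinger equation \cite{BIK}.
Existence, symmetry and decay are studied in \cite{EPB,FW,BIK}.
Bahri, Ibrahim and Kikuchi \cite{BIK} single out uniqueness and nondegeneracy as open problems, and note that the anisotropy is an obstacle to the method of \cite{FL,FLS}.
The closest result we know is that of Gou, Hajaiej and Stefanov \cite{GHS}.
In the plane and for subcritical $p$, they obtain uniqueness under a nondegeneracy assumption, which they remove for $s$ close to $1$.
Critical inequalities and their extremals are studied in \cite{MSS} for a Grushin version of $L$.
As far as we know, the uniqueness of extremals of \eqref{sob} had not been established.

Here we solve this problem for all $n$ and $s$.

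\subsection{Solutions and ground states}

We treat at the same time the equations
\begin{equation}\label{eq}
Lu+\kappa u=u^p\quad\text{in }\R^{n+1},\qquad\text{with}\quad
\begin{cases}\kappa=0,\ \ p=p_*,&\text{or}\\ \kappa=1,\ \ 1<p<p_*.\end{cases}
\end{equation}
The energy space is $\cH=\cD$ if $\kappa=0$, and $\cH=\cD\cap L^2$ if $\kappa=1$.
By a \emph{solution} we always mean a positive weak solution in $\cH$.
Given a solution $u$, we write
\[q=p-1,\qquad V=u^q,\qquad J=L+\kappa-pV,\]
and $\ker J$ denotes the kernel of $J$ in $\cH$.
As in \cite{FLS}, we call $u$ a \emph{ground state} if it has Morse index one, that is, if
\begin{equation}\label{index}
(Jw,w)\ge0\qquad\text{for all $w\in\cH$ with }\int u^pw=0.
\end{equation}
Nonnegative local minimizers of $(E(v)+\kappa\|v\|_2^2)/\|v\|_{p+1}^2$ are multiples of ground states.

A function is \emph{symmetric} if it depends only on $|x|$ and $|y|$. It is \emph{symmetric decreasing} if, in addition, it is nonincreasing in each of these two variables.
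Every solution is symmetric decreasing after a translation (Lemma \ref{basic}), and we always assume that this translation has been made.
Finally, we set
\[T_\lambda u=\lambda^{2/q}\,u\circ\delta_\lambda,\qquad \Lambda u=\partial_\lambda T_\lambda u\big|_{\lambda=1}=\frac2q\,u+\frac1s\,x\cdot\nabla_xu+y\,u_y.\]

\subsection{Total positivity}

Our theorems depend on the following property, which holds for all solutions and not only for ground states.
For a symmetric function $f$, let
\[\bar f(a,y)=\frac1{|B_a|}\int_{B_a}f(x,y)\,dx,\qquad \bar f(0,y)=f(0,y),\]
where $B_a\subset\R^n$ is the ball of radius $a$ centered at the origin.

\begin{prop}\label{tp}
Let $u$ be any solution of \eqref{eq}. Then,
\begin{equation}\label{TP}
\bar u(a,y)\,\bar u(a',y')\ge\bar u(a',y)\,\bar u(a,y')\qquad\text{for }0\le a\le a',\ \ 0\le y\le y'.
\end{equation}
\end{prop}

In the language of \cite{Ka}, $\bar u$ is totally positive of order two.
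In words, the profile $u(\cdot,y)$ becomes more spread out as $|y|$ grows.

\subsection{Main result}

The main theorem is the following.

\begin{thm}\label{main}
Let $n\ge1$ and $s\in(0,1)$.
There is a positive, symmetric decreasing solution $U$ of $LU=U^{p_*}$ such that equality holds in \eqref{sob} exactly for the functions in
\[\cM=\bigl\{c\,(T_\lambda U)(\,\cdot-z_0)\ :\ c\in\R,\ \lambda>0,\ z_0\in\R^{n+1}\bigr\}.\]
Moreover, $U$ is nondegenerate:
\[\ker\bigl(L-p_*U^{p_*-1}\bigr)={\rm span}\{\partial_{x_1}U,\dots,\partial_{x_n}U,\ \partial_yU,\ \Lambda U\}.\]
\end{thm}

As a consequence we find a quantitative form of \eqref{sob}.

\begin{cor}\label{stab}
There is $c>0$, depending only on $n$ and $s$, such that
\[E(v)-S\|v\|_{2^*}^2\ge c\inf_{w\in\cM}E(v-w)\qquad\text{for all }v\in\cD.\]
\end{cor}

\subsection{Subcritical equations}

The proof of Theorem \ref{main} goes through the next result, which answers the questions in \cite{BIK} and removes the assumption in \cite{GHS}.

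\begin{thm}\label{sub}
Let $n\ge1$, $s\in(0,1)$, and $1<p<p_*$.
Then, $Lu+u=u^p$ has exactly one ground state up to translations, and $\ker J$ is spanned by its first derivatives.
\end{thm}

Two limitations should be noted.
We do not exclude positive solutions of higher Morse index.
Also, the proof of Proposition \ref{tp} uses that the local variable $y$ is one-dimensional.

\subsection{Ingredients of the proof}

The main difficulty is to determine the symmetric elements of $\ker J$.
In radial problems this is done by counting the sign changes of the second eigenfunction \cite{FL,FLS}.
Here we show instead that some second eigenfunction $v$ is \emph{monotone relative to the first one} $g$, in the sense that $\bar v/\bar g$ is nonincreasing in $a$ and in $|y|$.
This is in the spirit of the FKG inequality \cite{FKG,KR}. Total positivity was used for one-dimensional solitary waves by Albert \cite{Al}.
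We work with averages because the fractional heat kernel is not totally positive.
In the variable $a$, our order is the reversed hazard rate order of statistics \cite{SS}.

The first ingredient is Proposition \ref{tp}.
Averaging over balls turns $(-\Delta)^s$ in $\R^n$ into $(-\Delta)^s$ in $\R^{n+2}$, and this gives a comparison principle at two points.
We double the variables, as in the concavity maximum principle \cite{Ko}.
Since solutions are unstable, the maximum principle cannot be applied directly.
We therefore slide one of the four factors in \eqref{TP} in the $y$ direction, following the idea of \cite{BN}.

The second ingredient is that, thanks to \eqref{TP}, the semigroup $e^{-tJ}$ preserves our order.
A monotone element $v\not\equiv0$ of $\ker J$ then satisfies
\[\int u^bv<0\qquad\text{for }0<b<p,\]
as long as the integrals involved converge.
If $\kappa=1$, the case $b=1$ contradicts the scaling identity $\int uv=0$.

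In the critical case there is no such contradiction, since $\Lambda u\in\ker J$. Moreover, zero is the bottom of the essential spectrum.
The third ingredient deals with this.
If the symmetric kernel had dimension two or more, it would contain an element decaying faster than the fundamental solution.
We add to $J$ a small potential $\varepsilon|y|^j$, with $j$ chosen so that only such elements have finite energy.
As $\varepsilon\to0$ we find a \emph{monotone} element with fast decay.
Fast decay means $\int u^{p-1}v=0$, and this contradicts the case $b=p-1$.

Theorem \ref{sub} then follows by continuation in $s$, as in \cite{FL,FLS}.
Finally, we show that every extremal of \eqref{sob} is a limit of subcritical ground states, so there can be only one.

\vspace{2mm}

Section \ref{sec-prop} collects basic facts on solutions, and Section \ref{sec-av} those on averages.
Proposition \ref{tp} is proved in Section \ref{sec-slide}.
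In Section \ref{sec-order} we study the linearized semigroup, and in Section \ref{sec-nondeg} we prove nondegeneracy.
Sections \ref{sec-sub} and \ref{sec-crit} contain the proofs of Theorems \ref{sub} and \ref{main}.
Two lemmas of a standard nature are proved in the appendices.

\section{Properties of $L$ and of solutions}\label{sec-prop}

In this section we gather the preliminary results. We denote by $C_0$ the continuous functions vanishing at infinity.

Let $\rho(z)=|x|^s+|y|$. This function is subadditive, and $|\{\rho<R\}|=cR^Q$.
The semigroup $P_t=e^{-tL}$ has kernel $p_t(x)h_t(y)$, where $h_t$ is the Gaussian kernel, and $p_t$ is radially decreasing with
\[p_t(x)\asymp t\,(t^{1/2s}+|x|)^{-n-2s},\qquad |\nabla p_t(x)|\le C\,t\,(t^{1/2s}+|x|)^{-n-2s-1}.\]
The first bound is in \cite{BG}. The second follows from it, since $-\nabla p_t(x)$ is $2\pi x$ times the kernel in dimension $n+2$.

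For $\kappa\ge0$, the kernel of $(L+\kappa)^{-1}$ is $K_\kappa=\int_0^\infty e^{-\kappa t}p_th_t\,dt$.
It is strictly decreasing in $|x|$ and in $|y|$.
If $\kappa>0$, then $K_\kappa$ and $\partial_yK_\kappa$ are integrable.
The function $\Gamma=K_0$ is $C^1$ away from the origin and satisfies $\Gamma\circ\delta_\lambda=\lambda^{2-Q}\Gamma$. Thus
\[K_\kappa\le\Gamma\asymp\rho^{2-Q}.\]
Set $\nu=q/(p+1)$, so that $\nu\le2/Q$, with equality in the critical case.
In both cases of \eqref{eq}, the weak Young inequality gives
\begin{equation}\label{young}
\|K_\kappa*f\|_t\le C\|f\|_r\qquad\text{if }\ \frac1r=\frac1t+\nu,\quad 1<r<t<\infty.
\end{equation}
Solutions of \eqref{eq} are the same as nonzero functions $u\in L^{p+1}$ with $u=K_\kappa*|u|^p$.

Note also that
\begin{equation}\label{rellich}
\|v-P_tv\|_2^2\le t\,E(v),\qquad \|P_tv\|_{C^1}\le C(t)\,E(v)^{1/2}.
\end{equation}
Hence $\cD$ is compactly embedded in $L^2_{\rm loc}$, and the form $w\mapsto\int Vw^2$ is compact on $\cH$ because $V\in L^{1/\nu}$.

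\begin{lem}\label{basic}
Let $u$ be a solution of \eqref{eq}.
\begin{itemize}
\item[(a)] We have $u\in C_0\cap C^1$ and $\ker J\subset C_0$. The functions $u_y$, $u_{yy}$ are bounded and continuous, and $u(\cdot,y)$ is bounded in $C^{1,s}(\R^n)$ uniformly in $y$. In particular, \eqref{eq} holds pointwise.
\item[(b)] After a translation, $u$ is symmetric and strictly decreasing in $|x|$ and $|y|$.
\item[(c)] Let $\kappa=0$. If $w$ is bounded and $|w|\le p\,\Gamma*(V|w|)$, then $|w|\le C(1+\rho)^{2-Q}$. This applies to $u$ and to every $w\in\ker J$. For the latter,
\begin{equation}\label{asym}
w=p\Bigl(\int Vw\Bigr)\Gamma+O(\rho^{1-Q})\qquad\text{as }\rho\to\infty.
\end{equation}
\end{itemize}
\end{lem}

The proof is given in Appendix I.
The next lemma reduces the study of $J$ to symmetric functions.

\begin{lem}\label{odd}
Let $u$ be a solution of \eqref{eq}.
\begin{itemize}
\item[(a)] The difference quotients that define $\nabla u$ and $\Lambda u$ converge weakly in $\cH$, and
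\begin{equation}\label{ids}
Ju=-q\,u^p,\qquad J\nabla u=0,\qquad J\Lambda u=-2\kappa u.
\end{equation}
\item[(b)] Let $\psi\in\cH$ solve $(L+\kappa)\psi=\theta V\psi$ with $0<\theta\le p$. If $\theta<p$, then $\psi$ is symmetric. If $\theta=p$, then $\psi$ is symmetric up to a linear combination of first derivatives of $u$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $w_t=(T_{1+t}u-u)/t$.
Since $LT_\lambda u+\lambda^2\kappa T_\lambda u=(T_\lambda u)^p$, we have
\[(L+\kappa)w_t=V_tw_t-\kappa(2+t)T_{1+t}u,\]
where $V_t\to pV$ uniformly and in $L^{1/\nu}$ as $t\to0$.
Also, $w_t\to\Lambda u$ locally uniformly.
We test the equation with $w_t$ and use that $V_t$ is small in $L^{1/\nu}$ outside a large ball.
This shows that $w_t$ is bounded in $\cH$, and we can pass to the limit.
Translations are treated in the same way.

(b) Let $e$ be a unit vector in $\R^n\times\{0\}$ or in $\{0\}\times\R$, and let $z^e$ be the reflection of $z$ across $e^\perp$.
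Assume first that $\psi$ is odd under this reflection.
In $\Sigma=\{z\cdot e>0\}$ we have $\psi=\theta\mathcal K(V\psi)$, where $\mathcal K$ has the positive symmetric kernel $K_\kappa(z-z')-K_\kappa(z^e-z')$.
The function $h=-\partial_eu\ge0$ satisfies $h=p\,\mathcal K(Vh)$, so it is positive in $\Sigma$.
Therefore
\[\int_\Sigma Vh|\psi|\le\theta\int_\Sigma Vh\,\mathcal K(V|\psi|)=\frac\theta p\int_\Sigma Vh|\psi|.\]
Hence $\psi=0$, or else $\theta=p$ and $\psi$ has constant sign in $\Sigma$.
In particular $\psi=0$ if $\int V\psi\,\partial_eu=0$.

In general, when $\theta=p$ we subtract a combination of derivatives of $u$ so that $\int V\psi\,\nabla u=0$.
Then the odd part of $\psi$ vanishes for every $e$ as above, and so $\psi$ is symmetric.
\end{proof}

\section{Averages and the fractional Laplacian}\label{sec-av}

Here we prove the comparison principle at two points.
In this section all functions are radial functions of $x\in\R^n$, and $\bar f(a)$ is the average of $f$ over $B_a$.

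Let $\cA=-(-\Delta)^s$ in $\R^n$, and let $\cA'$ be the same operator in $\R^{n+2}$.
We regard $\bar f$ as a radial function in $\R^{n+2}$.
Since $\bar f(a)=n\int_0^1f(ta)t^{n-1}dt$, it belongs to $C^{1,s}$ if $f$ does.
From $f=\bar f+\frac an\bar f'$ we get
\[\overline{\Delta f}=\frac naf'=\bar f''+\frac{n+1}a\bar f'.\]
Thus averaging intertwines the heat semigroups of $\R^n$ and $\R^{n+2}$; this is a form of Bochner's relation.
By subordination,
\begin{equation}\label{shift}
\overline{e^{t\cA}f}=e^{t\cA'}\bar f,\qquad \overline{\cA f}=\cA'\bar f,
\end{equation}
for bounded continuous $f$ and for $f\in C^{1,s}(\R^n)$, respectively.

\begin{lem}\label{two}
Let $\alpha,\beta,\gamma\in C^{1,s}(\R^n)$ be radial, with $\alpha$ positive and nonincreasing. Assume that
\begin{equation}\label{touch}
\frac{\bar\gamma(b)}{\bar\alpha(b)}\le\frac{\bar\beta(b')}{\bar\alpha(b')}\quad\text{for all }0\le b\le b',\qquad
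\frac{\bar\gamma(a)}{\bar\alpha(a)}=\frac{\bar\beta(a')}{\bar\alpha(a')}=c,
\end{equation}
for some $0\le a<a'$ and $c\in\R$. Then,
\[\frac{\cA'(\bar\beta-c\bar\alpha)(a')}{\bar\alpha(a')}\ge\frac{\cA'(\bar\gamma-c\bar\alpha)(a)}{\bar\alpha(a)}.\]
\end{lem}

\begin{proof}
On radial functions, $\cA'F(b)={\rm PV}\int_0^\infty(F(r)-F(b))\,k(b,r)\,dr$, where
\[k(b,r)=c_{n+2,s}\,r^{n+1}\int_{S^{n+1}}|be_1-r\theta|^{-n-2-2s}\,d\theta.\]
The function $|X|^{-n-2-2s}$ is subharmonic in $\R^{n+2}\setminus\{0\}$. Hence the last integral equals
$\max\{b,r\}^{-n-2-2s}$ times an increasing function of $\min\{b,r\}/\max\{b,r\}$.
It follows that $k(b,r)$ is increasing in $b$ for $b<r$, and that $b^nk(b,r)$ is decreasing in $b$ for $b>r$.
Now $\bar\alpha(b)$ is nonincreasing and $b^n\bar\alpha(b)$ is increasing. Thus $\ell(b,r)=k(b,r)/\bar\alpha(b)$ satisfies
\[\ell(a',r)\le\ell(a,r)\quad\text{for }r<a,\qquad \ell(a',r)\ge\ell(a,r)\quad\text{for }r>a'.\]

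Let $F=\bar\beta-c\bar\alpha$ and $G=\bar\gamma-c\bar\alpha$. By \eqref{touch},
\[F\ge G\ \text{ in }[0,\infty),\qquad F\ge0=F(a')\ \text{ in }[a,\infty),\qquad G\le0=G(a)\ \text{ in }[0,a'].\]
We have to show that
\[\int_0^\infty\bigl(F(r)\,\ell(a',r)-G(r)\,\ell(a,r)\bigr)\,dr\ge0.\]
The integral converges absolutely, since $F'(a')=G'(a)=0$ and $1+s>2s$.
For $r<a$ the integrand is at least $G(r)(\ell(a',r)-\ell(a,r))\ge0$.
For $a<r<a'$ it is nonnegative because $F\ge0\ge G$.
For $r>a'$ it is at least $F(r)(\ell(a',r)-\ell(a,r))\ge0$.
\end{proof}

A first consequence is the following.

\begin{lem}\label{heat}
Let $\alpha,\gamma\in C_0(\R^n)$ be radial, with $\alpha$ positive and nonincreasing and $|\gamma|\le C\alpha$.
Let $\alpha_t=e^{t\cA}\alpha$ and $\gamma_t=e^{t\cA}\gamma$.
If $\bar\gamma/\bar\alpha$ is nondecreasing, then so is $\bar\gamma_t/\bar\alpha_t$ for all $t>0$.
\end{lem}

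\begin{proof}
Let $\varepsilon>0$ and $\beta_t=\gamma_t+\varepsilon(1+t)$. It suffices to show that
\[D(t,a,a')=\frac{\bar\beta_t(a')}{\bar\alpha_t(a')}-\frac{\bar\gamma_t(a)}{\bar\alpha_t(a)}>0\qquad\text{for }0\le a\le a'.\]
This holds for $t=0$ and for $a=a'$.
It also holds for large $a'$, locally uniformly in $t$, since $D\ge\varepsilon/\bar\alpha_t(a')-2C$.
If it fails, there is a first time $t>0$ at which $D$ vanishes at some $a<a'$, and there $\partial_tD\le0$.
But \eqref{shift} and Lemma \ref{two} give $\partial_tD\ge\varepsilon/\bar\alpha_t(a')>0$.
\end{proof}

\section{The sliding method}\label{sec-slide}

This section is devoted to Proposition \ref{tp}.
We first need the counterpart of Lemma \ref{two} for the nonlinear term.
Let us write
\[N(f,b)=\overline{f^p}(b)\big/\bar f(b).\]

\begin{lem}\label{power}
Let $\alpha,\beta,\gamma$ be positive, continuous, radial functions in $\R^n$, with $\alpha$ strictly decreasing and $\gamma$ nonincreasing.
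Assume that \eqref{touch} holds with $0\le a<a'$ and $c<1$. Then,
\[N(\beta,a')-N(\alpha,a')>N(\gamma,a)-N(\alpha,a).\]
\end{lem}

\begin{proof}
We use the Hardy--Littlewood--P\'olya inequality: if $\varphi,\psi\ge0$ are radial, $\varphi$ is nonincreasing, and $\bar\varphi\le\bar\psi$ in $(0,b]$, then $\int_{B_b}\varphi^p\le\int_{B_b}\psi^p$.
It follows from $\psi^p\ge\varphi^p+p\varphi^q(\psi-\varphi)$ and the layer cake formula for $\varphi^q$.

Since $\bar\gamma\le c\bar\alpha$ in $[0,a']$, this inequality gives
\[\omega:=c^p\int_{B_a}\alpha^p-\int_{B_a}\gamma^p\ge0.\]
If $a>0$, then $b\mapsto\int_{B_b}(\gamma-c\alpha)$ has an interior maximum at $a$, and so $\gamma(a)=c\alpha(a)$.
Thus the function $\varphi$ equal to $\gamma$ in $B_a$ and to $c\alpha$ outside $B_a$ is nonincreasing.
Its average is $\bar\gamma$ in $[0,a]$ and $c\bar\alpha$ in $[a,a']$, so that $\bar\varphi\le\bar\beta$ in $[0,a']$.
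Hence
\[\int_{B_{a'}}\beta^p\ge\int_{B_{a'}}\varphi^p=c^p\int_{B_{a'}}\alpha^p-\omega.\]
With $A(b)=\int_{B_b}\alpha$, we have found that
\[N(\beta,a')\ge c^qN(\alpha,a')-\frac\omega{cA(a')},\qquad N(\gamma,a)=c^qN(\alpha,a)-\frac\omega{cA(a)}.\]
If $a=0$, the same holds without the terms containing $\omega$.
Since $A(a)<A(a')$,
\[N(\beta,a')-N(\alpha,a')-N(\gamma,a)+N(\alpha,a)\ge(1-c^q)\bigl(N(\alpha,a)-N(\alpha,a')\bigr).\]
The right hand side is positive because $\alpha$ is strictly decreasing.
\end{proof}

We are ready for the

\begin{proof}[Proof of Proposition \ref{tp}]
For $\tau>0$, consider the function
\[Z_\tau(a,a',y,y')=\frac{\bar u(a,y'+\tau)\,\bar u(a',y)}{\bar u(a,y)}-\bar u(a',y')\]
in the set $\Omega=\{0\le a\le a',\ |y|\le y'\}$.
We will show that $Z_\tau\le0$ for all $\tau>0$. Then \eqref{TP} follows by letting $\tau\to0$.

By monotonicity,
\begin{equation}\label{small}
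\frac{\bar u(a,y'+\tau)\,\bar u(a',y)}{\bar u(a,y)}\le\min\bigl\{u(0,y'+\tau),\ \bar u(a',0)\bigr\}.
\end{equation}
In particular, $Z_\tau\to0$ as $a'+y'\to\infty$. Let
\[\zeta(y')=2-\frac1{1+y'},\qquad M=M(\tau)=\sup_\Omega\frac{Z_\tau}{\zeta(y')}\ge0.\]

\emph{Step 1.} We claim that there is $R$, independent of $\tau$, with the following property: if the supremum is attained at $(a,a',y,y')$, then $M>0$ and $a'+y'\le R$.

We have $Z_\tau<0$ when $a=a'$ and when $|y|=y'$. Thus $a<a'$ and $|y|<y'$ at the maximum point. Set
\[m=M\zeta(y'),\qquad\alpha=u(\cdot,y),\qquad\beta=u(\cdot,y')+m,\qquad\gamma=u(\cdot,y'+\tau).\]
Then \eqref{touch} holds, and $0<c<1$ because $y'+\tau>|y|$.

The function $\log\bar u(a,\cdot)-\log\bar u(a',\cdot)$ has a local minimum at $y$.
Likewise, $\log(\bar u(a',\cdot)+M\zeta)-\log\bar u(a,\cdot+\tau)$ has a local minimum at $y'$.
The first and second order conditions give
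\[\frac{\bar u_{yy}(a,y)}{\bar\alpha(a)}\ge\frac{\bar u_{yy}(a',y)}{\bar\alpha(a')},\qquad
\frac{\bar u_{yy}(a',y')+M\zeta''(y')}{\bar\beta(a')}\ge\frac{\bar u_{yy}(a,y'+\tau)}{\bar\gamma(a)}.\]
Lemma \ref{two}, divided by $c$, says that
\[\frac{\cA'\bar\beta}{\bar\beta}(a')-\frac{\cA'\bar\alpha}{\bar\alpha}(a')\ge\frac{\cA'\bar\gamma}{\bar\gamma}(a)-\frac{\cA'\bar\alpha}{\bar\alpha}(a).\]
We add these three inequalities and the one in Lemma \ref{power}.
By \eqref{shift}, the averaged equation is
\[\cA'\bar u+\bar u_{yy}+\overline{u^p}=\kappa\bar u.\]
Using it at the points $(a,y)$, $(a',y)$ and $(a,y'+\tau)$, we obtain
\[\cA'\bar\beta(a')+\bar u_{yy}(a',y')+M\zeta''(y')+\overline{\beta^p}(a')>\kappa\bar\beta(a').\]
Subtracting the averaged equation at $(a',y')$,
\[M(\kappa\zeta-\zeta'')(y')<\overline{\beta^p-(\beta-m)^p}\,(a')\le p\,M\zeta(y')\,\overline{\beta^q}(a').\]
Therefore $M>0$ and, since $1\le\zeta\le2$,
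\begin{equation}\label{key}
\kappa+(1+y')^{-3}<p\,\overline{\beta^q}(a').
\end{equation}

By \eqref{small}, $m\le\min\{u(0,y'),\bar u(a',0)\}$. Hence $\beta\le2u(0,y')$.
If $\kappa=1$, then \eqref{key} bounds $y'$ because $u\in C_0$.
If $\kappa=0$, it bounds $y'$ because $u(0,y')^q\le C(1+y')^{-4}$, by Lemma \ref{basic}(c).
Finally, $\beta\le u(\cdot,0)+\bar u(a',0)$. Thus $\overline{\beta^q}(a')$ is small for large $a'$, and \eqref{key} bounds $a'$ as well.
The claim is proved.

\emph{Step 2.} Let $\Omega_R=\Omega\cap\{a'+y'\le R\}$, a compact set.
If $M(\tau)>0$, then the supremum is attained, and by Step 1 it is attained in $\Omega_R$.
If $M(\tau)=0$, then by Step 1 it is not attained. Hence
\[M(\tau)=0\quad\Longleftrightarrow\quad\max_{\Omega_R}Z_\tau\le0\quad\Longleftrightarrow\quad\max_{\Omega_R}Z_\tau<0.\]
The set of these $\tau$ is therefore closed and open in $(0,\infty)$.
By \eqref{small}, it contains every $\tau$ with $u(0,\tau)<\bar u(R,R)$. Thus it is all of $(0,\infty)$.
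\end{proof}

\section{An order preserved by the linearized equation}\label{sec-order}

Our aim now is to produce a monotone second eigenfunction.

\begin{defi}
Let $f$ and $g\ge0$ be symmetric. We write $f\preceq g$ if
\[\bar f(a,y)\,\bar g(a',y')\ge\bar f(a',y')\,\bar g(a,y)\]
for all $0<a\le a'$ and almost all $0\le y\le y'$.
We say that $g$ is \emph{totally positive} if it satisfies \eqref{TP} in the same sense.
We say that $g$ is \emph{admissible} if $g\in C_0$ is positive, symmetric decreasing and totally positive, and $g_y$ is continuous in $\{y>0\}$.
\end{defi}

Both $\preceq$ and total positivity pass to limits in $L^2_{\rm loc}$.
For continuous $f$ and $g>0$, the relation $f\preceq g$ means that $\bar f/\bar g$ is nonincreasing in $a$ and in $y\ge0$.
It is transitive on positive functions, and it is unchanged if a multiple of $g$ is added to $f$.
By Proposition \ref{tp}, every solution is admissible.

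\begin{prop}\label{mono}
Let $u$ be a ground state, and let $W=\varepsilon|y|^j$ with $\varepsilon\ge0$, $j>0$.
Consider $H=J+W$ on the space $L^2_\sym$ of symmetric functions in $L^2$.
Assume that its first min-max value is negative, and that the second one, $\mu$, lies below the essential spectrum.

Then, the first eigenfunction $g\ge0$ is symmetric decreasing and totally positive, and $g\preceq u$.
Moreover, there is an eigenfunction $v\not\equiv0$ with eigenvalue $\mu$ such that $v\preceq g$.
\end{prop}

The proof requires three lemmas.
The first concerns continuous radial functions in $\R^n$.
Given such a function $h>0$, let
\[\av\varphi_{h,a}=\int_{B_a}\varphi h\Big/\int_{B_a}h.\]
We say that $\varphi$ is \emph{$h$-decreasing} if $\av\varphi_{h,a}$ is nonincreasing in $a$, or equivalently if $\varphi(a)\le\av\varphi_{h,a}$ for all $a$.
Nonincreasing functions are $h$-decreasing for every $h$.

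\begin{lem}\label{cov}
Let $\varphi$ and $\psi$ be $h$-decreasing. Then,
\begin{itemize}
\item[(a)] $\av{\varphi\psi}_{h,a}\ge\av\varphi_{h,a}\av\psi_{h,a}$ for all $a$.
\item[(b)] If $\psi>0$, then $\av\varphi_{\psi h,a}\ge\av\varphi_{h,a}$, and $\varphi$ is $\psi h$-decreasing.
\item[(c)] If $\varphi,\psi\ge0$, then $\varphi\psi$ is $h$-decreasing.
\end{itemize}
\end{lem}

\begin{proof}
Taking $t=\int_{B_a}h$ as the variable, we compute
\[\frac d{dt}\Bigl[t\bigl(\av{\varphi\psi}-\av\varphi\av\psi\bigr)\Bigr]=\bigl(\varphi(a)-\av\varphi\bigr)\bigl(\psi(a)-\av\psi\bigr)\ge0.\]
This gives (a), and (b) and (c) follow from (a).
\end{proof}

The second lemma deals with multiplication. Its part (b) is the reason why we need Proposition \ref{tp}.

\begin{lem}\label{mult}
Let $g$ be admissible.
\begin{itemize}
\item[(a)] If $\varphi$ is continuous and symmetric decreasing, then $\varphi g\preceq g$.
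\item[(b)] Let $u$ be any admissible function with $g\preceq u$. Let $w=\chi(u)$, where $\chi(t)=t^b$ or $\chi(t)=1+ct^b$, with $b,c>0$.
Then $wg$ is admissible, and $wf\preceq wg$ for every continuous $f\preceq g$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Monotonicity in $a$ is clear. Let $0\le y\le y'$, and write $g^y=g(\cdot,y)$.
Total positivity says that $g^y/g^{y'}$ is $g^{y'}$-decreasing. By Lemma \ref{cov}(b),
\begin{equation}\label{slices}
\av{\varphi^{y'}}_{g^{y'},a}\le\av{\varphi^y}_{g^{y'},a}\le\av{\varphi^y}_{g^y,a}.
\end{equation}

(b) Fix $y>0$, and for a positive function $h$ write $\psi_h=-\partial_y\log h(\cdot,y)$.
Since $-\partial_y\log\bar h(a,y)=\av{\psi_h}_{h,a}$, the function $h$ is totally positive if and only if $\psi_h$ is $h$-decreasing for every $y>0$.

Now $\psi_u$ and $g/u$ are $u$-decreasing. By Lemma \ref{cov}(b), $\psi_u$ is $g$-decreasing.
Since $w$ is nonincreasing, the same lemma shows that $\psi_u$ and $\psi_g$ are $wg$-decreasing.
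We have $\psi_w=\theta\psi_u$, where $\psi_u\ge0$ and where $\theta=u\chi'(u)/\chi(u)\ge0$ is nonincreasing in $|x|$.
By Lemma \ref{cov}(c),
\begin{equation}\label{psiw}
\psi_w\ \text{ is $wg$-decreasing}.
\end{equation}
Hence $\psi_{wg}=\psi_w+\psi_g$ is $wg$-decreasing, and $wg$ is admissible.

Let $\Phi=\bar f/\bar g$ and $\Psi=\overline{wf}/\overline{wg}$.
By Lemma \ref{cov}(b), $\Psi$ is nonincreasing in $a$.
The layer cake formula for $w$ gives
\[\Psi(a,y)=\int_{[0,a]}\Phi(r,y)\,d\pi_y(r),\]
where $\pi_y$ is the probability measure on $[0,a]$ with
\[\pi_y([0,r])=\frac{\int_{B_r}wg}{\int_{B_a}wg}\left(1-\frac{w(r,y)}{\av w_{g,r}}\right)\qquad\text{for }r<a.\]
Both factors are nonnegative. The first is nonincreasing in $y$, because $wg$ is totally positive.
So is the second, because Lemma \ref{cov}(b) and \eqref{psiw} yield
\[-\partial_y\log\av w_{g,r}=\av{\psi_w}_{wg,r}+\av{\psi_g}_{wg,r}-\av{\psi_g}_{g,r}\ge\psi_w(r)=-\partial_y\log w(r,y).\]
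Thus $\pi_y$ is stochastically increasing in $y$.
Since $\Phi$ is nonincreasing in both variables, $\Psi$ is nonincreasing in $y$.
\end{proof}

The third lemma deals with diffusion.

\begin{lem}\label{diff}
Let $g$ be admissible, and let $f\preceq g$ be continuous with $|f|\le Cg$.
Then, $P_tg$ is admissible and $P_tf\preceq P_tg$.
\end{lem}

\begin{proof}
We treat separately the two factors of $P_t$, each of which preserves the class of positive symmetric decreasing functions in $C_0$.
The continuity of $\partial_yP_tg$ is clear.
Let $\Phi=\bar f/\bar g$.

The heat semigroup in $y$ acts on even functions through the kernel
\[k(y,\eta)=c_t\,e^{-(y^2+\eta^2)/4t}\cosh(y\eta/2t),\qquad y,\eta\ge0.\]
The new quotient of averages is $\int\Phi(a,\eta)\,d\pi_{a,y}(\eta)$, where $\pi_{a,y}$ is the probability measure with density proportional to $k(y,\eta)\bar g(a,\eta)$.
If $a\le a'$ and $y\le y'$, then $d\pi_{a',y'}/d\pi_{a,y}$ is nondecreasing in $\eta$. Hence the new quotient is nonincreasing in $a$ and $y$.
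For the same reason, the integral of $\bar g(a',\eta)/\bar g(a,\eta)$ against $\pi_{a,y}$ is nondecreasing in $y$. This is the total positivity of the new function $g$.

For $e^{t\cA}$, total positivity follows from Lemma \ref{heat} with $\alpha=g^y$ and $\gamma=g^{y'}$.
Monotonicity of the new quotient in $a$ follows from the same lemma with $\gamma=-f^y$.
By \eqref{shift}, this quotient is the mean of $\Phi(r,y)$ with respect to a measure proportional to $\bar g(r,y)\,m_a(dr)$, where $m_a\ge0$ does not depend on $y$.
Since $\bar g(r,y')/\bar g(r,y)$ is nondecreasing in $r$, the quotient is nonincreasing in $y$.
\end{proof}

We finish the section with the

\begin{proof}[Proof of Proposition \ref{mono}]
\emph{Step 1.} Let $\varphi$ be bounded, continuous and symmetric decreasing, and let $c\in\R$. Set $g_0=u^p$ and $f_0=(\varphi-c)u^p$. These functions belong to $L^2$ by Lemma \ref{basic}.
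We claim that $e^{-tH}g_0$ is symmetric decreasing and totally positive, and that
\begin{equation}\label{flow}
e^{-tH}g_0\preceq u,\qquad e^{-tH}f_0\preceq e^{-tH}g_0\qquad\text{for all }t>0.
\end{equation}

We discretize the nonlinear equation together with the linear one. Let $\delta=t/N$ and $u_0=u$, and define
\begin{align*}
u_{k+1}&=e^{-\kappa\delta}P_\delta\bigl((1+\delta u_k^q)\,u_k\bigr),\\
g_{k+1}&=e^{-\kappa\delta}P_\delta\bigl(e^{-\delta W}w_k\,g_k\bigr),\qquad\text{where }w_k=1+\delta p\,u_k^q.
\end{align*}
Define $f_k$ by the same rule as $g_k$. Clearly $|f_k|\le Cg_k$ and $g_k\le C_ku_k$.

Let us check by induction that $u_k$ and $g_k$ are admissible, with $g_k\preceq u_k$ and $f_k\preceq g_k$.
For $k=0$ this follows from Proposition \ref{tp} and Lemma \ref{mult}.
Assume it for $k$. By Lemma \ref{mult}(b), the functions $(1+\delta u_k^q)u_k$ and $w_kg_k$ are admissible, and $w_kf_k\preceq w_kg_k$.
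The last two properties are not affected by the factor $e^{-\delta W}$, which depends only on $|y|$ and is nonincreasing.
Furthermore,
\[e^{-\delta W}w_kg_k\ \preceq\ w_kg_k\ \preceq\ w_ku_k\ \preceq\ (1+\delta u_k^q)u_k.\]
The middle relation is Lemma \ref{mult}(b). The other two follow from Lemma \ref{mult}(a), since $(1+\delta pu_k^q)/(1+\delta u_k^q)$ is symmetric decreasing.
Lemma \ref{diff} completes the induction.

Now let $N\to\infty$. We have $u=e^{-\kappa\delta}P_\delta u+\int_0^\delta e^{-\kappa r}P_ru^p\,dr$ with $u^p\in C_0$.
Thus $u$ satisfies the recursion for $u_k$ up to an error $o(\delta)$ in $L^\infty$.
By the discrete Gronwall inequality, $\max_{k\le N}\|u_k-u\|_\infty\to0$.
Hence $w_k=e^{\delta pV}+o(\delta)$ in $L^\infty$, uniformly in $k\le N$.
The Trotter product formula \cite{Kato} then gives $g_N\to e^{-tH}g_0$ and $f_N\to e^{-tH}f_0$ in $L^2$. The claim follows.

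\emph{Step 2.} By \eqref{index} we have $\mu\ge0$, so the first eigenvalue $-\lambda<0$ is simple.
Its eigenfunction $g$ can be taken nonnegative, since $E(|g|)\le E(g)$.
As $t\to\infty$, the functions $e^{-\lambda t}e^{-tH}g_0$ converge in $L^2$ to a positive multiple of $g$. This proves the assertions on $g$.

Given $\varphi$, choose $c$ so that $f_0\perp g$.
Then $e^{\mu t}e^{-tH}f_0$ converges to the projection $v$ of $f_0$ onto $\ker(H-\mu)$, and $v\preceq g$ by \eqref{flow}.
The functions $\varphi u^p$ span a dense subspace of $L^2_\sym$. Hence the corresponding $f_0$ span a dense subspace of $g^\perp$, and $v\not\equiv0$ for some $\varphi$.
\end{proof}

\section{Nondegeneracy}\label{sec-nondeg}

In this section we determine the symmetric part of $\ker J$.

\begin{prop}\label{nondeg}
Let $u$ be a ground state of \eqref{eq}, and let $w\in\ker J$ be symmetric.
If $\kappa=1$, then $w=0$. If $\kappa=0$, then $w$ is a multiple of $\Lambda u$.
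\end{prop}

We will use the following correlation inequality.

\begin{lem}\label{sign}
Let $u$ be a solution, let $g\preceq u$ be admissible, and let $f\preceq g$ be continuous, with $f\not\equiv0$.
Let $0<b<p$, and assume that $u^bf$ and $u^bg$ are integrable. Then,
\[\int u^pf=0\qquad\Longrightarrow\qquad\int u^bf<0.\]
\end{lem}

\begin{proof}
Let $F=u^bf$, $G=u^bg$, and $h=u^{p-b}$.
By Lemma \ref{mult}(b), $G$ is admissible and $\Phi=\bar F/\bar G$ is nonincreasing in $a$ and $|y|$.
For almost every $y$, set
\[m(y)=\int_{\R^n}G\,dx,\qquad\phi(y)=\frac1{m(y)}\int_{\R^n}F\,dx,\qquad e(y)=\frac1{m(y)}\int_{\R^n}Gh\,dx.\]
Then $\phi(y)=\lim_{a\to\infty}\Phi(a,y)$ is nonincreasing in $|y|$.
The function $e$ is strictly decreasing in $|y|$. Indeed, apply \eqref{slices} to $h$ and $G$ with $a=\infty$, and note that the first inequality there is strict.

The superlevel sets of $h(\cdot,y)$ are the balls $B_a$, and $\int_{B_a}F\ge\phi(y)\int_{B_a}G$.
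Using this and then Chebyshev's integral inequality, we find
\[0=\int Fh\ge\int\phi\,e\,m\,dy\ge\frac{\int e\,m\,dy}{\int m\,dy}\int\phi\,m\,dy.\]
Hence $\int F=\int\phi\,m\,dy\le0$.
If $\int F=0$, both inequalities are equalities.
The second forces $\phi$ to be constant, and thus zero. The first then forces $\Phi\equiv0$, that is, $f\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nondeg}]
We start with a remark. Let $g\in L^2$ be nonnegative and nonzero, with $Jg=-\lambda g$ and $\lambda>0$.
Then $g=pK_{\kappa+\lambda}*(Vg)$. Since $V\in C_0$, iterating Young's inequality shows that $g$ is bounded. It follows that $g\in C_0$, that $g>0$, and that $g_y$ is continuous.
Thus $g$ is admissible as soon as it is symmetric decreasing and totally positive.

\vspace{2mm}
\noindent\textbf{Case 1}: $\kappa=1$.
Assume that $w\not\equiv0$.
The essential spectrum of $J$ is contained in $[1,\infty)$, and $(Ju,u)<0$. By \eqref{index}, the second eigenvalue of $J$ in $L^2_\sym$ is zero.
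Proposition \ref{mono} with $W=0$ gives an admissible $g\preceq u$ and a nonzero $v\in\ker J$ with $v\preceq g$.
By \eqref{ids}, we have $\int u^pv=0$ and $\int uv=0$.
This contradicts Lemma \ref{sign} with $b=1$.

\vspace{2mm}
\noindent\textbf{Case 2}: $\kappa=0$.
Now $\Lambda u\in\ker J$, and $\Lambda u(0)>0$.
It is enough to show that the functional $w\mapsto\int Vw$ is injective on the symmetric part of $\ker J$.
Assume, on the contrary, that $w\not\equiv0$ and $\int Vw=0$.

Fix an exponent $j$ with
\[\max\{0,Q-4\}<j<Q-2.\]
Then $|y|^j\rho^{2-2Q}$ is integrable in $\{\rho>1\}$, while $|y|^j\rho^{4-2Q}$ is not.
Thus, by \eqref{asym}, for every $f\in\ker J$ we have
\begin{equation}\label{fast}
\int Vf=0\qquad\Longleftrightarrow\qquad\int|y|^jf^2<\infty.
\end{equation}
Note that \eqref{asym} also gives $w\in L^2$.

\emph{Step 1.} Let $H_\varepsilon=J+\varepsilon|y|^j$, with $\varepsilon>0$ small. By scaling in $y$,
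\begin{equation}\label{osc}
-\partial_{yy}+\tau|y|^j\ge c_j\,\tau^{2/(2+j)}\qquad\text{for all }\tau>0,
\end{equation}
with $c_j>0$. Since $V\in C_0$, the essential spectrum of $H_\varepsilon$ is contained in $[c_j\varepsilon^{2/(2+j)},\infty)$.

Since $(Ju,u)<0$, there is a symmetric $\varphi\in C_c^\infty$ with $(J\varphi,\varphi)<0$.
The form of $J$ is nonpositive on the plane spanned by $\varphi$ and $w$.
Hence the first two min-max values $-\lambda_\varepsilon$ and $\mu_\varepsilon$ of $H_\varepsilon$ in $L^2_\sym$ satisfy
\[0<c\le\lambda_\varepsilon\le C,\qquad\mu_\varepsilon\le C\varepsilon.\]
For small $\varepsilon$, both lie below the essential spectrum, and Proposition \ref{mono} applies.
Let $g_\varepsilon$ and $v_\varepsilon\preceq g_\varepsilon$ be the eigenfunctions it provides, normalized in $L^2$.

\emph{Step 2.} Choose $t_\varepsilon$ so that $f_\varepsilon=v_\varepsilon-t_\varepsilon g_\varepsilon$ satisfies $\int u^pf_\varepsilon=0$. Then $f_\varepsilon\preceq g_\varepsilon$, and
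\[(Jf_\varepsilon,f_\varepsilon)+\varepsilon\int|y|^jf_\varepsilon^2+\lambda_\varepsilon t_\varepsilon^2=\mu_\varepsilon\le C\varepsilon.\]
By \eqref{index}, the three terms on the left are nonnegative. Therefore
\[(Jf_\varepsilon,f_\varepsilon)\to0,\qquad\int|y|^jf_\varepsilon^2\le C,\qquad\|f_\varepsilon\|_2\to1.\]
In particular, $f_\varepsilon$ is bounded in $\cD\cap L^2$.
Using \eqref{osc} with a small fixed $\tau$, we get $E(f_\varepsilon)\ge c>0$. Hence $\int Vf_\varepsilon^2$ is bounded away from zero.

Along a sequence $\varepsilon\to0$, the functions $f_\varepsilon$ converge weakly in $\cD\cap L^2$ and strongly in $L^2_{\rm loc}$ to some $f\not\equiv0$, with
\[\int u^pf=0,\qquad(Jf,f)\le0,\qquad\int|y|^jf^2<\infty.\]
By \eqref{index}, $f$ minimizes the form of $J$ among functions orthogonal to $u^p$. Thus $Jf$ is a multiple of $u^p$.
Since $(Jf,u)=-q\int u^pf=0$, we conclude that $f\in\ker J$.
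By \eqref{fast},
\begin{equation}\label{zero}
\int u^{p-1}f=0.
\end{equation}

\emph{Step 3.} We have $E(g_\varepsilon)+\lambda_\varepsilon\le p\int Vg_\varepsilon^2$.
Hence, along a subsequence, $g_\varepsilon$ converges in the same way to a nonzero $g\ge0$ with $Jg=-\lambda g$ and $\lambda>0$.
Passing to the limit, $g$ is symmetric decreasing and totally positive, $g\preceq u$, and $f\preceq g$.
By the initial remark, $g$ is admissible and $g\le p\,\Gamma*(Vg)$.
By Lemma \ref{basic}(c), the functions $Vg$ and $Vf$ are $O(\rho^{-Q-2})$, and thus integrable.
Now Lemma \ref{sign} with $b=p-1$ contradicts \eqref{zero}.
\end{proof}

\section{Uniqueness: the subcritical case}\label{sec-sub}

We next deform the equation to the local one, as in \cite{FL,FLS}.
We use the following known result \cite{Kw,We}; see also \cite{CGNT}.
For subcritical $p>1$, the equation $-\Delta u+u=u^p$ has a unique positive solution in $H^1(\R^{n+1})$ up to translations. It has Morse index one, and the kernel of its linearization is spanned by its first derivatives.

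\begin{proof}[Proof of Theorem \ref{sub}]
The description of $\ker J$ follows from Lemma \ref{odd} and Proposition \ref{nondeg}.

For $\sigma\in[s,1]$, let $L_\sigma=(-\Delta_x)^\sigma-\partial_{yy}$ and $R_\sigma=(L_\sigma+1)^{-1}$.
The exponent $p$ is subcritical for all these operators.
We have $L_\sigma+1\ge L$, so $R_\sigma$ is bounded from $L^{(2^*)'}$ to $L^{2^*}$ uniformly in $\sigma$.
It is also norm continuous in $\sigma$ as an operator in $L^2$.
By interpolation, it is norm continuous from $L^{(p+1)/p}$ to $L^{p+1}$.
Let
\[\mathcal F=\bigl\{(\sigma,u)\in[s,1]\times L^{p+1}_\sym\ :\ u\text{ is a ground state of }L_\sigma u+u=u^p\bigr\}.\]

\emph{Step 1.} The projection $\mathcal F\to[s,1]$ is a local homeomorphism.

The map $u\mapsto u-R_\sigma|u|^p$ is $C^1$ in $L^{p+1}_\sym$. Both this map and its derivative are jointly continuous in $(\sigma,u)$.
At a point of $\mathcal F$, the derivative $I-pR_\sigma V$ is a compact perturbation of the identity.
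It is injective, by Proposition \ref{nondeg} if $\sigma<1$ and by the result quoted above if $\sigma=1$.
By the implicit function theorem, the nearby solutions form a continuous curve parametrized by $\sigma$.

These solutions are ground states. Indeed, by Lemma \ref{odd}(b), a solution is a ground state if and only if the second largest eigenvalue of the compact operator $V^{1/2}R_\sigma V^{1/2}$ in $L^2_\sym$ is at most $1/p$.
This eigenvalue is continuous in $(\sigma,u)$, and on $\mathcal F$ it is strictly less than $1/p$.

\emph{Step 2.} The set $\mathcal F$ is compact.

Let $(\sigma,u)\in\mathcal F$ with $\sigma<1$. The constants below do not depend on this pair.
The Sobolev inequality gives $\|u\|_{p+1}\ge c$.
From \eqref{ids} we get $2\int u^2=q\int u^p\Lambda u$. Computing the last integral by differentiating $\int(T_\lambda u)^{p+1}$, we find
\begin{equation}\label{poho}
\int u^2=\Bigl(1-\frac{q\,(1+n/\sigma)}{2(p+1)}\Bigr)\int u^{p+1}\ge c\int u^{p+1}.
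\end{equation}

Let $\chi(t)=\max\{-1,\min\{t,1\}\}$ and $R\ge1$. Let $\eta$ be one of the functions $\chi(R^{-1/\sigma}x_i)$ or $\chi(y/R)$.
Testing the equation with $u\eta^2$,
\begin{align*}
\bigl((L_\sigma+1-V)(u\eta),u\eta\bigr)
&=\frac{c_{n,\sigma}}2\iiint\frac{u(x,y)u(x',y)\,|\eta(x,y)-\eta(x',y)|^2}{|x-x'|^{n+2\sigma}}+\int u^2\eta_y^2\\
&\le\frac C{R^2}\int u^2.
\end{align*}
Since $u\eta$ is odd, \eqref{index} shows that the left hand side is at least $q\int u^{p+1}\eta^2$.
It is also at least $\int u^2\eta^2-\int u^{p+1}\eta^2$.
Hence $\int u^2\eta^2\le CR^{-2}\int u^2$.
Summing over the choices of $\eta$, we find a box $D_R$, independent of $\sigma$, with
\begin{equation}\label{tight}
\int_{\R^{n+1}\setminus D_R}u^2\le\frac C{R^2}\int u^2.
\end{equation}

For a large fixed $R$, this gives $\int u^2\le2\int_{D_R}u^2\le C\|u\|_{p+1}^2$.
By \eqref{poho}, $\|u\|_{p+1}\le C$. Thus $u$ is bounded in $\cD\cap L^2$.
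By \eqref{rellich} and \eqref{tight}, these functions form a precompact set in $L^2$, and by interpolation also in $L^{p+1}$.
Limits are nonzero solutions, and they are ground states by the continuity of the eigenvalue in Step 1.

\vspace{2mm}

By Steps 1 and 2, the number of points of $\mathcal F$ over $\sigma$ is finite and locally constant. It equals one for $\sigma=1$, and therefore also for $\sigma=s$.
\end{proof}

\section{Uniqueness: the critical case}\label{sec-crit}

In this section we prove Theorem \ref{main} and Corollary \ref{stab}.
Here $T_\lambda$ is the critical scaling, which preserves both $E$ and the $L^{2^*}$ norm. We write $\cR(v)=E(v)/\|v\|_{2^*}^2$.

We need two lemmas. The first is proved in Appendix II.

\begin{lem}\label{cc}
Inequality \eqref{sob} holds with $S>0$.
If $\|v_k\|_{2^*}=1$ and $E(v_k)\to S$, then a subsequence converges in $\cD$ after translations and scalings.
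In particular, extremals exist.
\end{lem}

If $v$ is an extremal, then so is $|v|$. After multiplying by a constant, $|v|$ is a ground state, and with $V=|v|^{p_*-1}$ we have both $v=\Gamma*(Vv)$ and $|v|=\Gamma*(V|v|)$.
Hence $v$ has constant sign.
It is therefore enough to study extremals $U$ which are symmetric decreasing ground states. We call these \emph{normalized}; they satisfy $\|U\|_{2^*}^{2^*-2}=S$.
Let $\cM_U$ be the set of all multiples, scalings and translates of $U$, and let ${\rm dist}$ be the distance in $\cD$.

The second lemma follows from nondegeneracy by the argument of \cite{BE}.

\begin{lem}\label{local}
Let $U$ be a normalized extremal. There is $c>0$ such that
\[E(v)-S\|v\|_{2^*}^2\ge c\,{\rm dist}(v,\cM_U)^2\qquad\text{whenever}\quad{\rm dist}(v,\cM_U)^2\le c\,E(v).\]
\end{lem}

\begin{proof}
The distance is attained, because $(T_\lambda U)(\cdot-z_0)\rightharpoonup0$ when $(\lambda,z_0)$ leaves every compact set.
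By invariance, we may assume that it is attained at $U$. Write $v=U+w$.
By Lemma \ref{odd}(a), $w$ is orthogonal in $\cD$ to $U$, $\nabla U$ and $\Lambda U$.
By \eqref{index}, Lemma \ref{odd}(b) and Proposition \ref{nondeg}, these functions span all the eigenspaces of $L\psi=\theta V\psi$ with $\theta\le p_*$.
This problem has discrete spectrum, and so $(Jw,w)\ge2c\,E(w)$ for some $c>0$.
Since $\int U^{p_*}w=0$, a Taylor expansion gives
\[E(v)-S\|v\|_{2^*}^2=(Jw,w)+o(E(w)),\]
and the lemma follows.
\end{proof}

We can finally give the

\begin{proof}[Proof of Theorem \ref{main}]
Nondegeneracy follows from Lemma \ref{odd} and Proposition \ref{nondeg}.

For $p<p_*$, let $U_p$ be the ground state of Theorem \ref{sub}.
Let $\cS$ be the set of nonzero symmetric decreasing functions in $\cD$.
Fix any normalized extremal $U$, and define
\[d(v)=\inf_{\lambda>0}\left\|\frac v{\|v\|_{2^*}}-\frac{T_\lambda U}{\|U\|_{2^*}}\right\|_{2^*},\qquad v\in\cS.\]
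This quantity is invariant under scalings and positive multiples. We will show that
\begin{equation}\label{goal}
d(U_p)\to0\qquad\text{as }p\uparrow p_*.
\end{equation}

\emph{Step 1.} A sequence of extremals that converges to $U$ in $L^{2^*}$ also converges in $\cD$.
Hence, by Lemma \ref{local}, there is $d_0>0$ such that every extremal in $\cS$ with $d\le d_0$ has $d=0$.
Together with Lemma \ref{cc}, this gives
\begin{equation}\label{gap}
v_k\in\cS,\quad d(v_k)\le d_0,\quad\cR(v_k)\to S\qquad\Longrightarrow\qquad d(v_k)\to0.
\end{equation}
Here we use that no translations are needed in Lemma \ref{cc} for sequences in $\cS$; see its proof.

\emph{Step 2.} Given $p<p_*$, define $\theta\in(0,1)$ by $\frac1{p+1}=\frac\theta{2^*}+\frac{1-\theta}2$, and let
\[\cR_\theta(v)=\frac{E(v)^\theta\,\|v\|_2^{2-2\theta}}{\|v\|_{p+1}^2},\qquad
m_\theta=\inf\bigl\{\cR_\theta(v)\ :\ v\in\cS\cap L^2,\ d(v)\le d_0\bigr\}.\]
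The functional $\cR_\theta$ is invariant under scalings and multiples, and $\cR_\theta\ge\cR^\theta\ge S^\theta$ by H\"older's inequality.
Testing with $(U-\varepsilon)_+$ for small $\varepsilon$, we see that $m_\theta\to S$ as $\theta\to1$.

Let $v_k$ be a minimizing sequence for $m_\theta$, normalized by $E(v_k)=\|v_k\|_2=1$. We may assume that it converges weakly to some $v$.
For fixed $t$, the functions $P_tv_k$ are symmetric decreasing, uniformly Lipschitz, and bounded in $L^2$.
Hence they tend to zero at infinity uniformly in $k$, and they are precompact in $L^\infty$ and in $L^{p+1}$.
By \eqref{rellich} and interpolation, $v_k-P_tv_k$ is uniformly small in $L^{p+1}$ for small $t$.
Thus $v_k\to v$ in $L^{p+1}$, and $\|v\|_{p+1}^2=1/m_\theta$. It follows that
\[S^\theta\le\cR_\theta(v)\le m_\theta\,E(v)^\theta\le m_\theta.\]
In particular, $\lim_kE(v_k-v)=1-E(v)$ tends to zero as $\theta\to1$.
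Moreover, $\limsup_k\cR(v_k)\le m_\theta^{1/\theta}$. So $\|v_k\|_{2^*}$ is bounded below and, by \eqref{gap}, $\limsup_kd(v_k)$ tends to zero as $\theta\to1$.
We conclude that
\[d(v)\to0\qquad\text{as }\theta\to1.\]
For $\theta$ close to $1$, therefore, $d(v)<d_0$ and $\cR_\theta(v)=m_\theta$.

\emph{Step 3.} Let $w$ be close to $v$ in $\cD\cap L^2$.
Let $w^*\in\cS$ be obtained from $|w|$ by symmetric decreasing rearrangement, first in $x$ and then in $y$.
This operation preserves Lebesgue norms and is a contraction in $L^{2^*}$. It does not increase $E$, by Riesz's inequality applied to $(P_tw,w)$; see \cite[Chapter 3]{LL}.
Hence $d(w^*)\le d_0$, and $\cR_\theta(w)\ge\cR_\theta(w^*)\ge m_\theta$.
Thus $v$ is a local minimizer of $\cR_\theta$ in $\cD\cap L^2$, with no constraint.

Rescale $v$ so that $E(v)/\theta=\|v\|_2^2/(1-\theta)$.
The inequality between arithmetic and geometric means gives
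\[E(w)+\|w\|_2^2\ge\theta^{-\theta}(1-\theta)^{\theta-1}E(w)^\theta\|w\|_2^{2-2\theta},\]
with equality for $w=v$.
So $v$ is a local minimizer of $(E(w)+\|w\|_2^2)/\|w\|_{p+1}^2$, and a multiple of $v$ is a ground state.
By Theorem \ref{sub}, this multiple is $U_p$. This proves \eqref{goal}.

\emph{Step 4.} Let $U'$ be another normalized extremal. Then \eqref{goal} holds both for $U$ and for $U'$.
Hence there are $\lambda_k>0$ such that $T_{\lambda_k}U\to U'$ in $L^{2^*}$.
Since $T_\lambda U\rightharpoonup0$ as $\lambda\to0$ or $\lambda\to\infty$, a subsequence of $\lambda_k$ converges to some $\lambda\in(0,\infty)$. Thus $U'=T_\lambda U$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
Otherwise, there are $v_k\notin\cM$ with $E(v_k)=1$ and
\[E(v_k)-S\|v_k\|_{2^*}^2=o\bigl({\rm dist}(v_k,\cM)^2\bigr).\]
Since ${\rm dist}(v_k,\cM)\le1$, we have $\cR(v_k)\to S$.
By Lemma \ref{cc} and Theorem \ref{main}, ${\rm dist}(v_k,\cM)\to0$. This contradicts Lemma \ref{local}.
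\end{proof}

\section*{Appendix I: Proof of Lemma \ref{basic}}

The arguments below adapt the regularity method of \cite{BK} and the moving plane method in integral form of \cite{CLO}; compare also \cite{FW}. We write $K=K_\kappa$.

\begin{proof}[Proof of Lemma \ref{basic}]
(a) Let $w\in L^{p+1}$ solve $w=\theta K*(Vw)$, with $\theta=1$ or $\theta=p$.
Split $V=V_1+V_2$, with $V_1$ small in $L^{1/\nu}$ and $V_2$ bounded with compact support. Then
\[w=\theta K*(V_1w)+h,\qquad h=\theta K*(V_2w).\]
Given $t\in[p+1,\infty)$, by \eqref{young} we can choose the splitting so that $w\mapsto\theta K*(V_1w)$ is a contraction in both $L^{p+1}$ and $L^t$.
If $w\in L^{t_0}$ and $1/t\ge1/t_0-\nu$, then $h\in L^t$, and the Neumann series gives $w\in L^t$.
After finitely many steps, $w\in L^t$ for all $t\in[p+1,\infty)$.
This applies first to $u$. Thus $Vw\in L^r$ for all $r\in[(p+1)/p,\infty)$.
Since $K\in L^b+L^{p+1}$ for $b>1$ close to $1$, we obtain $w\in C_0$.

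Next write $u=K_1*F$, with $F=(1-\kappa)u+u^p$.
The bounds on $p_t$ give $\|K_1(\cdot+\xi,\cdot)-K_1\|_1\le C|\xi|^s$.
So convolution with $K_1$ raises the H\"older--Zygmund regularity in $x$ by $s$, uniformly in $y$.
The map $u\mapsto F$ preserves $C^{0,\alpha}$ for $\alpha\le1$, and sends $C^{1,\alpha}$ to $C^{1,\min\{\alpha,q\}}$.
Finitely many iterations give the $C^{1,s}$ bound in $x$.
Finally, $u_y=\partial_yK_1*F$ and $u_{yy}=\partial_yK_1*F_y$ are bounded and continuous.

(b) Let $e$ be a unit vector in $\R^n\times\{0\}$ or in $\{0\}\times\R$.
Let $\Sigma_t=\{z\cdot e>t\}$, let $z^t$ be the reflection of $z$ across $\partial\Sigma_t$, and let $u^t(z)=u(z^t)$. Then
\[(u-u^t)(z)=\int_{\Sigma_t}\bigl(K(z-z')-K(z^t-z')\bigr)\bigl(u^p-(u^t)^p\bigr)(z')\,dz',\]
and the kernel is positive for $z\in\Sigma_t$.
With $O_t=\Sigma_t\cap\{u>u^t\}$, inequality \eqref{young} gives
\[\|u-u^t\|_{L^{p+1}(O_t)}\le C\,\|u\|_{L^{p+1}(O_t)}^q\,\|u-u^t\|_{L^{p+1}(O_t)}.\]
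Thus $O_t$ is empty whenever $\|u\|_{L^{p+1}(O_t)}$ is small, and in particular for large $t$.
Let $t_0$ be the smallest number such that $O_t=\emptyset$ for all $t\ge t_0$.
If $u\not\equiv u^{t_0}$, the identity above gives $u<u^{t_0}$ in $\Sigma_{t_0}$. Then $\|u\|_{L^{p+1}(O_t)}\to0$ as $t\uparrow t_0$, which contradicts the choice of $t_0$.
So $u$ is even across $\partial\Sigma_{t_0}$ and, by the same identity, strictly decreasing away from it.
All these hyperplanes contain the maximum point of $u$, and (b) follows.

(c) Let $\omega=(1+\rho)^{2-Q}$, and take now $V_1=V\chi_{\{\rho>R\}}$ with $R$ large.
For bounded $w$ we have $\Gamma*(V_2|w|)\le C\omega$, and $\omega\in L^t$ for all $t>Q/(Q-2)$.
The contraction argument in (a) works for these $t$ and gives $u\in L^t$. Hence $V\in L^{r}$ for some $r\in(1,Q/2)$.
It follows that $\|\Gamma*V_1\|_\infty\to0$ as $R\to\infty$.

Distinguishing whether or not $\rho(z')\ge\rho(z)/2$, we see that
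\[\Gamma(z-z')\,\omega(z')\le C\,\omega(z)\bigl(\Gamma(z-z')+\Gamma(z')\bigr).\]
So, for large $R$, the operator $\mathcal Tf=p\,\Gamma*(V_1f)$ satisfies $\mathcal T1\le1/2$ and $\mathcal T\omega\le\omega/2$.
Iterating $|w|\le\mathcal T|w|+C\omega$, we obtain $|w|\le2C\omega$.

Finally, let $w\in\ker J$. Then $w=\Gamma*F$ with $F=pVw$ and $|F|\le C(1+\rho)^{-Q-2}$.
Since $\Gamma$ is homogeneous and $C^1$ away from the origin,
\[|\Gamma(z-z')-\Gamma(z)|\le C\rho(z')\,\rho(z)^{1-Q}\qquad\text{if }\rho(z')\le\rho(z)/2.\]
Moreover, $\rho F$ is integrable, and the integral of $(\Gamma(z-z')+\Gamma(z))|F(z')|$ over $\{\rho(z')>\rho(z)/2\}$ is $O(\rho(z)^{-Q})$.
This proves \eqref{asym}.
\end{proof}

\section*{Appendix II: Proof of Lemma \ref{cc}}

We use the level set argument of Ledoux \cite{Le} and the Brezis--Lieb lemma \cite{BL}.

\begin{proof}[Proof of Lemma \ref{cc}]
Let $\ell=|\xi|^{2s}+\eta^2$ be the symbol of $L$, and let
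\[A=A(v)=\sup_{t>0}t^{(Q-2)/4}\|P_tv\|_\infty.\]
Since $\int e^{-2t\ell}\ell^{-1}\,d\xi\,d\eta=Ct^{1-Q/2}$, the Cauchy--Schwarz inequality gives $A\le CE(v)^{1/2}$.

Given $h>0$, let $t(h)=(2A/h)^{2^*-2}$, so that $|P_{t(h)}v|\le h/2$. Then
\[|\{|v|>h\}|\le4h^{-2}\|v-P_{t(h)}v\|_2^2.\]
We multiply by $h^{2^*-1}$, integrate, and change variables from $h$ to $t$. This gives
\[\|v\|_{2^*}^{2^*}\le CA^{2^*-2}\int|\hat v|^2\int_0^\infty(1-e^{-t\ell})^2\,\frac{dt}{t^2}\,d\xi\,d\eta=CA^{2^*-2}E(v),\]
and \eqref{sob} follows.

For a sequence as in the statement, the last inequality gives $A(v_k)\ge c>0$.
After a scaling and a translation, $|P_1v_k(0)|\ge c/2$.
If $v_k$ is symmetric decreasing, then so is $P_1v_k$, and no translation is needed.
A subsequence converges weakly and almost everywhere to some $v\not\equiv0$.
Let $m=\|v\|_{2^*}^{2^*}\in(0,1]$.
By the Brezis--Lieb lemma, $\|v_k-v\|_{2^*}^{2^*}\to1-m$. Therefore
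\[S=E(v)+\lim_kE(v_k-v)\ge S\bigl(m^{2/2^*}+(1-m)^{2/2^*}\bigr).\]
This forces $m=1$, and then $E(v_k-v)\to0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J. P. Albert, \emph{Positivity properties and stability of solitary-wave solutions of model equations for long waves}, Comm. Partial Differential Equations 17 (1992), 1--22.

\bibitem{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976), 573--598.

\bibitem{BIK} Y. Bahri, S. Ibrahim, H. Kikuchi, \emph{Remarks on solitary waves and Cauchy problem for a half-wave-Schr\"odinger equations}, arXiv:1810.01385.

\bibitem{BN} H. Berestycki, L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991), 1--37.

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BG} R. M. Blumenthal, R. K. Getoor, \emph{Some theorems on stable processes}, Trans. Amer. Math. Soc. 95 (1960), 263--273.

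\bibitem{BK} H. Brezis, T. Kato, \emph{Remarks on the Schr\"odinger operator with singular complex potentials}, J. Math. Pures Appl. 58 (1979), 137--151.

\bibitem{BL} H. Brezis, E. H. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. 88 (1983), 486--490.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007), 1070--1111.

\bibitem{CFW} S. Chen, R. L. Frank, T. Weth, \emph{Remainder terms in the fractional Sobolev inequality}, Indiana Univ. Math. J. 62 (2013), 1381--1397.

\bibitem{CLO} W. Chen, C. Li, B. Ou, \emph{Classification of solutions for an integral equation}, Comm. Pure Appl. Math. 59 (2006), 330--343.

\bibitem{EPB} A. Esfahani, A. Pastor, J. L. Bona, \emph{Stability and decay properties of solitary-wave solutions to the generalized BO--ZK equation}, Adv. Differential Equations 20 (2015), 801--834.

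\bibitem{FW} P. Felmer, Y. Wang, \emph{Qualitative properties of positive solutions for mixed integro-differential equations}, arXiv:1710.03413.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn, J. Ginibre, \emph{Correlation inequalities on some partially ordered sets}, Comm. Math. Phys. 22 (1971), 89--103.

\bibitem{FL} R. L. Frank, E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.

\bibitem{FLS} R. L. Frank, E. Lenzmann, L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

\bibitem{GHS} T. Gou, H. Hajaiej, A. G. Stefanov, \emph{On the solitary waves for anisotropic nonlinear Schr\"odinger models on the plane}, arXiv:2303.03312.

\bibitem{Ka} S. Karlin, \emph{Total Positivity}, Stanford University Press, 1968.

\bibitem{KR} S. Karlin, Y. Rinott, \emph{Classes of orderings of measures and related correlation inequalities I}, J. Multivariate Anal. 10 (1980), 467--498.

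\bibitem{Kato} T. Kato, \emph{Trotter's product formula for an arbitrary pair of self-adjoint contraction semigroups}, in: Topics in Functional Analysis, Academic Press, 1978, 185--195.

\bibitem{Ko} N. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. 32 (1983), 603--614.

\bibitem{Kw} M. K. Kwong, \emph{Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{Le} M. Ledoux, \emph{On improved Sobolev embedding theorems}, Math. Res. Lett. 10 (2003), 659--669.

\bibitem{Li} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983), 349--374.

\bibitem{LL} E. H. Lieb, M. Loss, \emph{Analysis}, 2nd ed., American Mathematical Society, 2001.

\bibitem{MSS} S. Malhotra, L. Sharma, K. Sreenadh, \emph{Critical Sobolev inequalities and extremals for a partially fractional Grushin operator}, arXiv:2610.09001.

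\bibitem{SS} M. Shaked, J. G. Shanthikumar, \emph{Stochastic Orders}, Springer, 2007.

\bibitem{Ta} G. Talenti, \emph{Best constant in Sobolev inequality}, Ann. Mat. Pura Appl. 110 (1976), 353--372.

\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. 16 (1985), 472--491.

\end{thebibliography}

\end{document}
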